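\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\isog}{isog}
\DeclareMathOperator{\im}{Im}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Units and Small Values of Polynomials in Singular Moduli}
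\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18 (primary), 11G15, 11G50, 11J25}

\begin{document}

\begin{abstract}
We prove an integral version of the Andr\'e--Oort conjecture for every hypersurface $P=0$ in $Y(1)^n$, with $n$ arbitrary, and for special points whose coordinates share a varying CM-field. Those points $x$ for which $P(x)$ is an algebraic unit lie on finitely many special subvarieties disjoint from the hypersurface. We also determine the norm of $P(x)$ asymptotically. The main new tool is a lower bound for $|P(x)|$ that goes beyond Liouville's inequality. The corresponding statements for roots of unity are open. Our proofs use the recent zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BK}, Bilu and K\"uhne proved an effective Andr\'e--Oort theorem for linear subvarieties of $Y(1)^n=\mathbb{A}^n$. Like Andr\'e \cite{An}, they exploit the fact that one conjugate of a singular modulus is much larger than the others. Equations $P(x_1,\dots,x_n)=0$ in singular moduli are now well understood. Pila \cite{Pi} described their solutions, and both sources of ineffectivity in his proof have since been removed (see \cite{Pi2}). In this article, we show that the dominant conjugate also controls how small a \emph{non-zero} value $P(x)$ can be. This allows us to treat the special points that avoid the hypersurface $V(P)$ modulo every prime.

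Such integrality questions have been answered in few cases. Habegger \cite{Ha} proved that, for fixed algebraic $\alpha$, the difference $x-\alpha$ is a unit for only finitely many singular moduli $x$. Bilu, Habegger and K\"uhne \cite{BHK} showed that no singular modulus is a unit, and $S$-units are treated in \cite{HMR}. Li \cite{Li} used formulas of Gross--Zagier type to show that a modular polynomial never takes a unit value at a special point. These results concern either one variable or a special divisor. They say nothing about a general linear form in two or more singular moduli.

We write $\Delta(x_i)$ for the discriminant of a singular modulus $x_i$. We call a special point $x=(x_1,\dots,x_n)$ \emph{isotypic} if its coordinates have the same CM-field. Neither this field nor the conductors are fixed. For example, any tuple of conjugate singular moduli is isotypic. For an isotypic point, we let $\Delta=\Delta(x)<0$ be the least common multiple of the $\Delta(x_i)$, and $\isog(x_i,x_{i'})$ the least degree of an isogeny between the corresponding elliptic curves.

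\begin{theorem}\label{thm:units}
Let $P\in\IQbar[X_1,\dots,X_n]$. There are finitely many special subvarieties of $Y(1)^n$, each disjoint from $V(P)$, whose union contains every isotypic special point $x$ such that $P(x)$ is an algebraic unit.
\end{theorem}

Behind this is an asymptotic formula. For $\alpha\in\IQbar^\times$, set $\cN(\alpha)=[\IQ(\alpha):\IQ]^{-1}\log|N_{\IQ(\alpha)/\IQ}(\alpha)|$. A sequence of isotypic special points is \emph{strict} if all $|\Delta(x_i)|$ and all $\isog(x_i,x_{i'})$, $i\neq i'$, tend to infinity. Equivalently, it eventually leaves each proper special subvariety.

\begin{theorem}\label{thm:norm}
Let $P\in\IQbar[X_1,\dots,X_n]$ be non-zero. Along any strict sequence of isotypic special points,
\[
\cN(P(x))=3\sum_{i=1}^n\deg_{X_i}(P)\log|\Delta(x_i)|+o(\log|\Delta|).
\]
\end{theorem}

Equidistribution alone cannot give this. Liouville's inequality allows a single conjugate of $P(x)$ to be as small as $\exp(-c[\IQ(x):\IQ]\log|\Delta|)$, and one such conjugate would cancel the whole main term. The degree $[\IQ(x):\IQ]$ equals $|\Delta|^{1/2}$ up to powers of $\log|\Delta|$, so our third theorem rules this out.

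\begin{theorem}\label{thm:lower}
Let $P\in\IQbar[X_1,\dots,X_n]$ and $0<\varepsilon<1$. There is a constant $c=c(P,\varepsilon)$ such that every isotypic special point $x$ with $P(x)\neq0$ satisfies
\[
\log|P(x)|\geq-c\log\max\{1,|x_1|,\dots,|x_n|\}-c\,|\Delta|^{1/2}\exp\bigl(-(\log|\Delta|)^{1-\varepsilon}\bigr).
\]
\end{theorem}

The first term is needed even for linear forms, as $j(\tau)+j(\tau+1/2)-1488$ vanishes at the cusp.

For torsion points of $\mathbb{G}_m^n$, the analogue of Theorem \ref{thm:units} is a case of Ih's conjecture \cite{BIR}, and that of Theorem \ref{thm:norm} is conjectured by Dimitrov and Habegger \cite{DH}. They prove both for essentially atoral polynomials and leave already $X+X^{-1}+Y+Y^{-1}-3$ open. The analogue of Theorem \ref{thm:lower} would be a bound $e^{-o(N)}$ for non-zero sums of a fixed number of $N$-th roots of unity. This is an open problem going back to Myerson \cite{My}; see \cite{Ch} for its present state. Our theorems put no condition on $P$. However, we do not treat points with several distinct CM-fields, whose degree can be much larger than the logarithm of any dominant conjugate. We also make no claim of effectivity. All three theorems depend on the quasi-Riemann hypothesis from the preprint \cite{OAI}, stated in Section \ref{sub:qrh}.

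Theorem \ref{thm:lower} is proved in Section \ref{sec:single}. The idea is to adjoin the dominant singular modulus $x_0$ of discriminant $\Delta$ as a new coordinate. If $P(x)$ is very small, then $(x_0,x)$ is very close to $\{\infty\}\times V(P)$, which has codimension \emph{two}. Hecke correspondences turn this into $m$ approximations, at $m$ different places, on one variety of dimension $n+1$. An auxiliary function of degree $D$ can vanish to order about $D/\sqrt m$ along all $m$ subvarieties, and this gains a factor $\sqrt m$ over Liouville's inequality. The gain in codimension two is familiar from bounds for greatest common divisors, as in \cite{BCZ}.

In Section \ref{sec:many}, we show that $P(x)$ has few small conjugates. This follows the pattern of Habegger's approximation theorem \cite{Ha2}, but we need polylogarithmic bounds that remain valid at the cusps. Theorems \ref{thm:units} and \ref{thm:norm} are deduced in Section \ref{sec:end}.

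\textbf{Notations and conventions.} We fix $\IQbar\subset\IC$ and write $\ee(z)=e^{2\pi\sqrt{-1}z}$ and $\br{z}=\max\{1,|z|\}$. We denote by $h$ the absolute logarithmic Weil height, by $\Phi_N$ the $N$-th modular polynomial, and by $\|P\|$ the sum of the absolute values of the coefficients of $P$. For $I\subseteq\{1,\dots,n\}$, the polynomial $P(x_I,\cdot)$ is obtained by substituting $x_i$ for $X_i$ for all $i\in I$. For an isotypic point we always write $\ell=\log|\Delta|$.

\section{Preliminaries}

\subsection{Special points}\label{sub:special}

We refer to \cite{La} for complex multiplication. Let $\cF$ be the standard fundamental domain in the upper half plane $\mathcal H$. For $z\in\IC$, let $\tau(z)\in\cF$ be the point with $j(\tau(z))=z$, and set $y(z)=\im\tau(z)$. This is the largest imaginary part in $j^{-1}(z)$. For a tuple, $y$ denotes the maximum over its coordinates. We have
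\begin{equation}\label{eq:y}
\log\br z=2\pi y(z)+O(1),\qquad y(z')\leq Ny(z)\ \text{ if }\Phi_N(z,z')=0.
\end{equation}
Let $\dist$ be the hyperbolic distance on $\SL_2(\IZ)\backslash\mathcal H=\IC$. The local expansions of $j$ give
\begin{equation}\label{eq:dist}
|z-z'|\gg\min\{1,\dist(z,z')\}^3.
\end{equation}
By \cite{BFZ}, distinct singular moduli $z,z'$ satisfy
\begin{equation}\label{eq:sep}
|z-z'|\geq\max\{|\Delta(z)|,|\Delta(z')|\}^{-4}.
\end{equation}
A non-scalar endomorphism of the curve with invariant $z$ has degree at least $|\Delta(z)|/4$. Hence
\begin{equation}\label{eq:distinct}
\text{distinct cyclic subgroups of order $<|\Delta(z)|^{1/2}/2$ have non-isomorphic quotients.}
\end{equation}

Let $x$ be isotypic with CM-field $K$. Write the order of discriminant $\Delta$ as $\cO=\IZ+\IZ\omega$ with $\omega\in\cF$, so that $\im\omega=|\Delta|^{1/2}/2$. The lattice $\IZ+\IZ\tau(x_i)$ contains $\cO$. Its index $n_i$ over $\cO$ satisfies
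\begin{equation}\label{eq:ni}
n_i\tau(x_i)\equiv\omega\pmod\IZ,\qquad n_i=\frac{|\Delta|^{1/2}}{2y(x_i)}=\isog(j(\omega),x_i),
\end{equation}
where the last equality uses (\ref{eq:y}).

We write $\Pr$ and $\IE$ for the Haar probability measure on $G=\Gal(K^{\mathrm{ab}}/K)$ and its integral. Thus $\IE\log\br{x_i^\sigma}=h(x_i)$. By the \emph{conjugates} of $x$ we mean the points $x^\sigma$, $\sigma\in G$. Their number $d$ lies between $3^{-n}\#\Pic(\cO)$ and $\#\Pic(\cO)$ by \cite[Lemma 1]{BK}.

A prime $p\nmid\Delta$ is called \emph{good} if it splits in $K$. For each good $p$, we choose a prime $\mathfrak p\mid p$ and a Frobenius element $\sigma_p\in G$. For a squarefree product $a$ of good primes, we define $\mathfrak a$ and $\sigma_a$ multiplicatively. Then $j(\Lambda)^{\sigma_a}=j(\mathfrak a^{-1}\Lambda)$ for every lattice $\Lambda$ stable under $\cO$.

\subsection{Primes, class numbers and heights}\label{sub:qrh}

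The quasi-Riemann hypothesis, in the form proved in \cite{OAI}, states that \emph{no Dirichlet $L$-function vanishes for $\mathrm{Re}(s)>11/12$}. We need it only for $\zeta(s)$ and the quadratic character $\chi$ of $K$. The explicit formula gives the prime number theorem for $\chi$ with error $O(T^{11/12}\log^2(|\Delta|T))$. Hence, for large $|\Delta|$,
\begin{equation}\label{eq:primes}
\#\{\text{good primes in }[T,2T]\}\gg T/\log T\qquad(T\geq\ell^{30}).
\end{equation}
It also gives $L(1,\chi)\gg1/\ell$ and $L'(1,\chi)/L(1,\chi)\ll\log(2\ell)$. By the class number formula,
\begin{equation}\label{eq:class}
|\Delta|^{1/2}\ell^{-2}\ll d\ll|\Delta|^{1/2}\ell.
\end{equation}
By the formulas of Chowla--Selberg and Nakkajima--Taguchi, the Faltings height attached to a singular modulus $z$ of conductor $f$ is
\[
h_F=\frac14\log|\Delta(z)|+\frac{L'(1,\chi)}{2L(1,\chi)}+O\Bigl(1+\sum_{p\mid f}\frac{\log p}{p}\Bigr).
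\]
Moreover $h(z)=12h_F+O(\log(2+h(z)))$; see \cite{Ha,BHK} and the references there. Therefore
\begin{equation}\label{eq:height}
h(z)=(3+o(1))\log|\Delta(z)|\qquad(|\Delta(z)|\to\infty).
\end{equation}

\subsection{A zero estimate}

The next lemma is Edixhoven's argument \cite{Ed}, with (\ref{eq:primes}) in place of the generalized Riemann hypothesis.

\begin{lemma}\label{lem:zero}
Let $x\in Y(1)^n$ be an isotypic special point and $B\geq\max\{2,\ell\}$. If a non-zero polynomial over $\IQ$ of degree at most $B$ vanishes at $x$, then one of the numbers $|\Delta(x_i)|$ and $\isog(x_i,x_{i'})$, $i\neq i'$, is at most $B^{O_n(1)}$.
\end{lemma}

\begin{proof}
We may assume that $|\Delta|$ is large. Let $Z\ni x$ be a proper $\IQ$-irreducible subvariety of degree $B^{O(1)}$. Choose a good prime $p$ with $\max\{3,\deg Z\}<p\leq B^{O(1)}$. Let $T_p$ be the Hecke correspondence acting on all coordinates. Then $x\in T_px^{\sigma_p}\subseteq T_pZ$, and $T_pZ$ has degree $B^{O(1)}$. If $Z\not\subseteq T_pZ$, we replace $Z$ by a $\IQ$-component of $Z\cap T_pZ$ through $x$ and start again.

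After at most $n$ steps we have $Z\subseteq T_pZ$. Every geometric component of $Z$ contains a special point, and $p>3$ exceeds the degrees of its coordinate projections. Under these conditions, \cite[Theorem 4.1]{Ed} says that the components are special. So either some coordinate is constant on each component, and then $[\IQ(x_i):\IQ]\leq\deg Z$, or $Z$ projects onto a curve $\Phi_N=0$, and then $N\leq\deg Z$. In the first case we conclude by (\ref{eq:class}).
\end{proof}

\subsection{Functional transcendence}\label{sub:ax}

For $\theta\in\mathcal H^r\times\IC^s$, we set
\[
\pi(\theta)=(j(\theta_1),\dots,j(\theta_r),\ee(\theta_{r+1}),\dots,\ee(\theta_{r+s})).
\]
Let the $\theta_i$ be germs of algebraic functions of one variable. Pila's Ax--Lindemann theorem \cite[Theorem 1.6]{Pi} states that the components of $\pi(\theta)$ are algebraically independent over $\IC$ under two conditions: $\theta_1,\dots,\theta_r$ are non-constant and lie in distinct $\GL_2^+(\IQ)$-orbits, and the other $\theta_i$ are $\IQ$-linearly independent modulo constants.

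Let $U=\{(e_2,e_4,e_6)\in\IC^3: e_4^3\neq e_6^2\}$ and $J=1728e_4^3/(e_4^3-e_6^2)$. The Eisenstein series $(E_2,E_4,E_6)$ form a trajectory of $2\pi\sqrt{-1}\,\mathcal R$, where
\[
\mathcal R=\tfrac1{12}(e_2^2-e_4)\partial_{e_2}+\tfrac13(e_2e_4-e_6)\partial_{e_4}+\tfrac12(e_2e_6-e_4^2)\partial_{e_6}.
\]
So do their quasimodular transforms by any $g\in\SL_2(\IC)$, and these transforms attain every initial value in $U$. Hence the restrictions of $J$ to trajectories are exactly the germs $j(g\theta)$.

For $k\geq1$, let $\cL=\cL(r,s,k)$ consist of the coordinates $\theta_1,\dots,\theta_r$ and the non-zero linear forms in $\theta_{r+1},\dots,\theta_{r+s}$ with coefficients in $\IZ\cap[-k,k]$. Uniform versions of Pila's theorem are well known, and we need the following one.

\begin{lemma}\label{lem:ax}
There is $N_0=N_0(r,k)$ with the following property. Let $\theta$ be a tuple of algebraic germs, and let $Q\neq0$ be a complex polynomial of degree at most $k$ with $Q(\pi(\theta))\equiv0$. Then $\lambda(\theta)$ is constant for some $\lambda\in\cL$, or $\Phi_N(j(\theta_i),j(\theta_{i'}))\equiv0$ for some $i<i'\leq r$ and $N\leq N_0$.
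\end{lemma}

\begin{proof}
Assume that no $\lambda(\theta)$ is constant. Express $\theta_{r+1},\dots,\theta_{r+s}$ in a basis of the group they generate modulo constants. By Pila's theorem, the monomials of degree at most $k$ in their exponentials are linearly independent over $\IC(j(\theta_1),\dots,j(\theta_r))$. So we may assume $s=0$.

Consider the pairs $(Q,e)$, with $Q\neq0$ of degree at most $k$ and $e\in U^r$, such that $Q(J_1,\dots,J_r)$ vanishes on the trajectory of $\mathcal R_1+\dots+\mathcal R_r$ through $e$. They form a complex algebraic variety. By Pila's theorem, it is covered by the countably many hypersurfaces $\Phi_N(J_i,J_{i'})=0$. It is therefore covered by those with $N\leq N_0$, for some $N_0$.

Now write $\theta_i=g_i\theta_{c(i)}$ with $g_i\in\GL_2^+(\IQ)$, using one representative $\theta_c$ for each orbit. By Pila's theorem, $Q$ vanishes at $(j(g_iz_{c(i)}))_i$ for all choices of $z_c\in\mathcal H$. Replacing each $z_c$ by $z_c+t$ gives a trajectory as above. So all these points lie on the finitely many hypersurfaces $\Phi_N=0$, $N\leq N_0$, and the lemma follows.
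\end{proof}

\subsection{Conjugates near the cusp}

We use Duke's theorem \cite{Du} with a power saving, extended to all discriminants as in \cite{CU} (see also Kowalski's appendix to \cite{Bi0}). It gives $\delta>0$ such that, for every singular modulus $z$, all $T,\rho>0$ and all $w\in\IC$,
\begin{equation}\label{eq:duke}
\Pr(y(z^\sigma)\geq T)\ll T^{-1}+|\Delta(z)|^{-\delta},\qquad
\Pr(|\tau(z^\sigma)-w|\leq\rho)\ll\rho+|\Delta(z)|^{-\delta}.
\end{equation}
Using (\ref{eq:duke}) if $T\leq|\Delta(z)|^\delta$ and (\ref{eq:height}) otherwise, we get
\begin{equation}\label{eq:trunc}
\IE\min\{y(z^\sigma),T\}\ll\log T\qquad(T\geq2).
\end{equation}

\begin{lemma}\label{lem:cusp}
For isotypic pairs with $\isog(x_1,x_2)\to\infty$, we have $\IE\min\{y(x_1^\sigma),y(x_2^\sigma)\}=o(\ell)$.
\end{lemma}

\begin{proof}
Fix $0<\varepsilon<1/4$ and put $T=|\Delta|^{2\varepsilon}$. By (\ref{eq:trunc}), those $\sigma$ for which the minimum is at most $T$ contribute $O(\varepsilon\ell)$.

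For any other $\sigma$, let $\tau_i=\tau(x_i^\sigma)$ and $y_i=\im\tau_i$. By (\ref{eq:ni}), there are coprime integers $a,b,a'$ with $a\tau_1+b=a'\tau_2$, $a,a'>0$ and $M=aa'\leq|\Delta|/T^2$. This relation defines a cyclic isogeny of degree $M$. It factors through the curve with period $a\tau_1$, and $\im(a\tau_1)=(My_1y_2)^{1/2}$. Let $C_i$ be the elliptic curve with invariant $x_i$. Conjugating back, we find
\[
\min\{y_1,y_2\}\leq\sum_\varphi(\deg\varphi)^{-1/2}\sum_{z}y(z^\sigma).
\]
Here $\varphi\colon C_1\to C_2$ runs over the cyclic isogenies of degree at most $|\Delta|/T^2$, and $z$ over the invariants of the quotients of $C_1$ by subgroups of $\ker\varphi$. There are $O_\varepsilon((\deg\varphi)^\varepsilon)$ such $z$, and $\IE\,y(z^\sigma)\ll\ell$ for each by (\ref{eq:height}).

Let $\varphi_1,\varphi_2$ be a basis of $\Hom(C_1,C_2)$. The discriminant of the degree form equals that of $\widehat\varphi_1\varphi_2\in K$. This element acts on both curves, so it lies in $\cO\setminus\IZ$. The discriminant thus has absolute value at least $|\Delta|$, and the form has $O(1+X|\Delta|^{-1/2})$ primitive vectors of degree at most $X$. Summing dyadically,
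\[
\sum_\varphi(\deg\varphi)^{\varepsilon-1/2}\ll\isog(x_1,x_2)^{\varepsilon-1/2}+|\Delta|^{-\varepsilon}=o(1).
\]
As $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\section{Small Values at a Single Conjugate}\label{sec:single}

We first prove Theorem \ref{thm:lower} for points in general position, uniformly in the polynomial.

\begin{lemma}\label{lem:core}
For each $n\geq0$ there is a constant $c$ with the following property. Let $x=(x_0,\dots,x_n)$ be an isotypic special point with $x_0=j(\omega)$, and let $B\geq\ell\geq c$. Assume that all $|\Delta(x_i)|$ and all $\isog(x_i,x_{i'})$, $i\neq i'$, are at least $B^{c\log\ell}$. Then
\[
\log|P(x_1,\dots,x_n)|\geq-|\Delta|^{1/2}/B
\]
for every non-zero $P\in\IZ[X_1,\dots,X_n]$ with $\deg P\leq B$ and $\log\|P\|\leq B$.
\end{lemma}

\begin{proof}
Implied constants depend only on $n$. We factor $P$ and use Gelfond's lemma. It then suffices to prove the lower bound $-|\Delta|^{1/2}/B^2$ for a non-constant irreducible $P$ with $\deg P\leq B$ and $\log\|P\|\ll B$. Set
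\[
t=\min\{\log|x_0|,\,-\log|P(x_1,\dots,x_n)|\}.
\]
We may assume $t>0$. Since $\log|x_0|\geq|\Delta|^{1/2}$, we have to show $t\leq|\Delta|^{1/2}/B^2$. The proof has four steps:
\begin{enumerate}
\item[Step 1.] We choose a level $N$ with many divisors and lift $x$ to $Y_0(N)^{n+1}$.
\item[Step 2.] For each $a\mid N$, we describe functions on $Y_0(N)$ by polynomials in $j(a\tau)$.
\item[Step 3.] We construct an auxiliary function on $Y_0(N)^{n+1}$.
\item[Step 4.] We estimate the norm of its value at the lift of $x$.
\end{enumerate}

\textit{Step 1.} By (\ref{eq:primes}), we can take for $N$ a product of $\lceil10\log_2B\rceil$ distinct good primes from $[\ell^{30},2\ell^{30}]$. Let $m$ be its number of divisors. Then
\[
B^{10}\leq m\leq N,\qquad\log N\ll\log B\log\ell\ll B.
\]
By taking $c$ large, we ensure that all $|\Delta(x_i)|$ and $\isog(x_i,x_{i'})$ exceed any prescribed power of $N$.

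Write $j_a(\tau)=j(a\tau)$. Let $\sigma\in G$, and let $\Lambda$ be a lattice with invariant $x_i^\sigma$. With $\mathfrak n$ the ideal attached to $N$, the group $\mathfrak n^{-1}\Lambda/\Lambda$ is cyclic of order $N$. After scaling, we therefore have $\Lambda=\IZ+\IZ\tau_{i,\sigma}$ and $\mathfrak n^{-1}\Lambda=N^{-1}\IZ+\IZ\tau_{i,\sigma}$ for some $\tau_{i,\sigma}\in\mathcal H$. It follows that
\begin{equation}\label{eq:lift}
j_a(\tau_{i,\sigma})=x_i^{\sigma\sigma_a}\qquad\text{for all }a\mid N.
\end{equation}
By (\ref{eq:distinct}), the $m$ elements $\sigma_a$ have distinct restrictions to $K(x_0)$. This field has degree $d$ over $K$ and contains all $x_i$.

\textit{Step 2.} Let $\psi=\deg_Y\Phi_N\leq N^2$, and set $D=N^5$ and $D'=D+2N\psi$. Fix $a\mid N$ and put $a'=N/a$. By the Atkin--Lehner involution, the field $\IQ(j,j_N)$ has degree $\psi$ over $\IQ(j_a)$. It is generated by $j_{a'}$, whose minimal polynomial is $\Phi_N(j_a,Y)$. Let $\Tr_a$ be the trace of this extension.

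Let $\eta$ be Dedekind's function and $v_a=\eta(\tau)^{24}/\eta(a\tau)^{24}\in\IQ(j,j_N)$. The functions $j,j_N,j_{a'},v_a$ are integral over $\IZ[j_a]$ (see \cite[Chapters 5 and 12]{La}). On all of $\mathcal H$ we have $|\eta(\tau)|^{24}\br{j(\tau)}\asymp(y(j(\tau))/\im\tau)^6$. With (\ref{eq:y}), this gives
\begin{equation}\label{eq:v}
1\ll|v_a|\br j/\br{j_a}\ll N^{12}.
\end{equation}
Also by (\ref{eq:y}), both $\br{j_N}$ and $\br{j_{a'}}$ are at most $e^{O(N)}\br{j_a}^N$. For $0\leq e\leq D$ and $0\leq b,b'<\psi$, we deduce that
\[
|j^ej_N^bv_a^Dj_{a'}^{b'}|\leq e^{O(D\log N)}\br{j_a}^{D'}\quad\text{on }\mathcal H.
\]
So the trace of this function is a polynomial in $j_a$ of degree at most $D'$, with integer coefficients of size $e^{O(DB)}$.

\textit{Step 3.} Consider functions of $(\tau_0,\dots,\tau_n)\in\mathcal H^{n+1}$ of the form
\[
A=\sum_{0\leq e_i\leq D}\ \sum_{0\leq b_i<\psi}u_{e,b}\prod_{i=0}^nj(\tau_i)^{e_i}j_N(\tau_i)^{b_i}.
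\]
There are $\psi^{n+1}(D+1)^{n+1}$ unknowns $u_{e,b}$, and $A=0$ only if all of them vanish. For $a\mid N$ and $b'\in\{0,\dots,\psi-1\}^{n+1}$, apply $\Tr_a$ in each variable to $A\prod_iv_a(\tau_i)^Dj_{a'}(\tau_i)^{b_i'}$. The result is a polynomial $T_{a,b'}(X_0,\dots,X_n)$ in $X_i=j_a(\tau_i)$, of partial degrees at most $D'$. Put $\mu=\lfloor c_1D/\sqrt{mB}\rfloor$ with a small constant $c_1>0$. We require, for all $a$ and $b'$, that
\begin{equation}\label{eq:cond}
\text{the coefficient of $X_0^e$ in $T_{a,b'}$ is divisible by $P^\mu$ whenever $e>D'-\mu$.}
\end{equation}

Among polynomials in $X_1,\dots,X_n$ of partial degrees at most $D'$, the multiples of $P^\mu$ have codimension at most $n\mu B(D'+1)^{n-1}$. So (\ref{eq:cond}) defines a rational subspace of codimension at most $m\psi^{n+1}n\mu^2B(D'+1)^{n-1}$. For small $c_1$, this is at most half the number of unknowns.

To bound the height of this subspace, assume that $P$ involves $X_1$, say. Take roots of unity $\zeta_2,\dots,\zeta_n$ with $P(X_1,\zeta_2,\dots,\zeta_n)\not\equiv0$ and solve for $X_1$. This gives a Zariski dense set of points of $V(P)$, of height $O(B)$. As $P$ is squarefree, divisibility by $P^\mu$ means that all divided derivatives of order less than $\mu$ vanish at these points. By Step 2, the subspace is thus cut out by linear forms of height $O(DB)$. Its height is therefore $O(DB)$ times its codimension. Siegel's lemma in the form of Bombieri and Vaaler \cite[Sections 2.8 and 2.9]{BG} gives a solution $A\neq0$ with integers $|u_{e,b}|\leq e^{O(DB)}$.

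Now $\|T_{a,b'}\|\leq e^{O(DB)}$. By Gelfond's lemma, the same bound holds for the quotients by $P^\mu$ in (\ref{eq:cond}). At the point $x$, the terms with $e\leq D'-\mu$ save a factor $|x_0|^{-\mu}$, and the others save $|P(x_1,\dots,x_n)|^\mu$. Hence
\begin{equation}\label{eq:T}
\log|T_{a,b'}(x)|\leq O(DB)-\mu t+D'\sum_i\log\br{x_i}.
\end{equation}

\textit{Step 4.} By (\ref{eq:lift}), there is an algebraic integer $\alpha\in K(x_0)$ with $\alpha^\sigma=A(\tau_{0,\sigma},\dots,\tau_{n,\sigma})$ for all $\sigma$. The norm of $A$ from $Y_0(N)^{n+1}$ to $Y(1)^{n+1}$ is a non-zero rational polynomial of degree $N^{O(1)}$. By Lemma \ref{lem:zero}, it does not vanish at $x$, so $\alpha\neq0$. For every $\sigma$, we have the trivial bound
\begin{equation}\label{eq:trivial}
\log|\alpha^\sigma|\leq O(DB)+D\sum_i\log\br{x_i^\sigma}+\psi\sum_i\log\br{x_i^{\sigma\sigma_N}}.
\end{equation}

We improve this for $\sigma=\sigma_a^{-1}$. Write $\Phi_N(j_a,Y)/(Y-j_{a'})=\sum_b\beta_bY^b$. Euler's formula for the basis dual to the powers of $j_{a'}$ gives
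\[
A\prod_iv_a(\tau_i)^D\,\partial_Y\Phi_N(j_a(\tau_i),j_{a'}(\tau_i))
=\sum_{b'}T_{a,b'}(j_a(\tau_0),\dots,j_a(\tau_n))\prod_i\beta_{b_i'}(\tau_i).
\]
Evaluate at $\tau_i=\tau_{i,\sigma}$, where $j_a(\tau_i)=x_i$. The roots of $\Phi_N(x_i,Y)$ are distinct by (\ref{eq:distinct}). By (\ref{eq:sep}), the values of $\partial_Y\Phi_N$ thus have absolute value at least $e^{-O(N^2\ell)}$. Up to sign, the $\beta_b$ are elementary symmetric functions of $\psi-1$ of these roots, so $\log|\beta_b|\leq O(N^3|\Delta|^{1/2})$ by (\ref{eq:y}). Together with (\ref{eq:T}) and the lower bound in (\ref{eq:v}), this yields
\begin{equation}\label{eq:gain}
\log|\alpha^\sigma|\leq O(DB+N^3|\Delta|^{1/2})+D\sum_i\log\br{x_i^\sigma}-\mu t.
\end{equation}

The norm of $\alpha$ to $K$ has absolute value at least $1$. We sum over $\Gal(K(x_0)/K)$, using (\ref{eq:gain}) for the $m$ elements $\sigma_a^{-1}$ and (\ref{eq:trivial}) for the others. Since $h(x_i)\ll\ell\leq B$, we obtain from (\ref{eq:class}) that
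\[
m\mu t\ll dDB+mN^3|\Delta|^{1/2}\ll DB^2|\Delta|^{1/2}.
\]
As $m\mu\gg D\sqrt{m/B}\geq DB^{9/2}$, we conclude that $t\ll B^{-5/2}|\Delta|^{1/2}$. This suffices for large $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We may assume that $P$ has algebraic integer coefficients and that $|\Delta|$ is large. Let $k=\deg P$ and $x_0=j(\omega)$. By the box principle, there is $B$ with $\log B=\ell^{1-\varepsilon}(\log\ell)^{2\kappa}$, $0\leq\kappa\leq(n+2)^2$, such that none of the numbers $|\Delta(x_i)|$ and $\isog(x_i,x_{i'})$, $0\leq i,i'\leq n$, lies in $(B,B^*]$. Here $B^*=B^{(\log\ell)^2}=|\Delta|^{o(1)}$. The condition $\isog(x_i,x_{i'})\leq B$ is then an equivalence relation. Let $S$ be the set of indices $i\geq1$ equivalent to $0$, and let $x'$ consist of the $x_i$ with $i\geq1$ and $i\notin S$. By (\ref{eq:ni}), we have $y(x')\leq|\Delta|^{1/2}/B^*$.

\textit{Step 1.} Let $P'$ be a polynomial of degree at most $k$. Assume that its coefficients are integers in a field of degree $B^{O(1)}$, with all conjugates bounded by $\exp(B^{O(1)})$. We claim that
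\begin{equation}\label{eq:claim}
P'(x')\neq0\quad\Longrightarrow\quad\log|P'(x')|\geq-|\Delta|^{1/2}/B^{n+1}.
\end{equation}
Among the coordinates of $x'$ with $|\Delta(x_i)|>B$, choose one from each equivalence class, and call the resulting tuple $z$. Every coordinate of $x'$ is a root of a class polynomial of discriminant at most $B$ in absolute value, or of some $\Phi_N(z_i,Y)$ with $N\leq B$. Replace $z$ by variables $Z$, and multiply $T-P'$ over all choices of these roots and all embeddings of the coefficient field. We obtain a non-zero $F\in\IZ[Z,T]$ with $F(z,P'(x'))=0$, such that $\deg F$ and $\log\|F\|$ are $B^{O(1)}$.

Dividing by a power of $T$, we may assume $F(Z,0)\neq0$. If $|P'(x')|\leq1$, then
\[
|F(z,0)|\leq|P'(x')|\exp\bigl(B^{O(1)}|\Delta|^{1/2}/B^*\bigr).
\]
Lemma \ref{lem:core} applies to $(x_0,z)$ and $F(Z,0)$, with a large fixed power of $B$ in place of $B$. This proves (\ref{eq:claim}), and also the theorem if $S$ is empty.

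\textit{Step 2.} Let $M=\prod_{i\in S}n_i\leq B^n$, $m_i=M/n_i$, $m=\max m_i$ and $t=\ee(\omega/M)$. By (\ref{eq:ni}), we have $\ee(\tau(x_i))=\zeta_it^{m_i}$ for $i\in S$, with $M$-th roots of unity $\zeta_i$. Write $\tilde\jmath(q)=q^{-1}+744+\cdots$ for the expansion of $j$. Substituting $q_i=\zeta_iT^{m_i}$, we define
\[
g(T)=P\bigl(x',(\tilde\jmath(q_i))_{i\in S}\bigr)\prod_{i\in S}q_i^k=\sum_{\nu\geq0}P_\nu(x')T^\nu .
\]
The $P_\nu$ have degree at most $k$. Their coefficients are integers in a field of degree $O(M)$, with conjugates of size $O(2^\nu)$ by Cauchy's estimate. Since $0<|g(t)|\leq|P(x)|$, there is a least $\nu_0$ with $P_{\nu_0}(x')\neq0$.

We show that $\nu_0\ll m$. Let $P_w$ be the polynomial of degree $k$ in the variables indexed by $S$ with indeterminate coefficients $w$. In the Noetherian ring $\IC[w,u][[q]]$, consider $F=P_w(\tilde\jmath(q))\prod q_i^k$ and the derivation $\mathcal D=\sum u_iq_i\partial_{q_i}$. There is a relation $\mathcal D^rF=\sum_{i<r}a_i\mathcal D^iF$ that depends only on $k$ and $S$. Specialize $P_w$ to $P(x',\cdot)/\|P(x',\cdot)\|$, and put $u_i=m_i/m$ and $q_i=\zeta_iT^{m_i}$. The coefficient of $T^{\nu_0}$ gives
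\[
(\nu_0/m)^r=\sum_{i<r}a_i(w,u,0)(\nu_0/m)^i.
\]
As $w$ and $u$ are bounded, so is $\nu_0/m$.

We have $\log|t|\leq-\pi|\Delta|^{1/2}/B^n$, and
\[
\sum_{\nu>\nu_0}|P_\nu(x')||t|^{\nu-\nu_0}\leq|t|\exp\bigl(O(B^n+|\Delta|^{1/2}/B^*)\bigr).
\]
By (\ref{eq:claim}), this is at most $|P_{\nu_0}(x')|/2$. Hence $|P(x)|\geq\frac12|P_{\nu_0}(x')||t|^{\nu_0}$. Finally $|t|^m\geq e^{-2\pi y(x)}$, so that $\log|P(x)|\geq-O(y(x))-|\Delta|^{1/2}/B$.
\end{proof}

\section{Small Values at Many Conjugates}\label{sec:many}

In this section all objects are terms of a sequence whose index is suppressed. Implied constants do not depend on that index. For a parameter $R\to\infty$, the symbol $R^\infty$ denotes a quantity that eventually exceeds each fixed power of $R$, and $R^{-\infty}$ denotes the reciprocal of such a quantity.

A finite set is \emph{large} if it has $R^\infty$ elements. To \emph{shrink} it is to pass to a subsequence and to a large subset. If a large set is divided into $R^{O(1)}$ parts, one part is large. Given a real function on a large set, we can shrink the set so that the function is everywhere at most $R^{O(1)}$ or everywhere at least $R^\infty$. To see this, consider its median.

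\subsection{A counting lemma}

We use the method of Bombieri and Pila \cite{BP}, with the choice of parameters from \cite{BNZ}. The combination of multiplicity estimates with an arithmetic Nullstellensatz is adapted from Binyamini \cite{Bi}. We need three results, in which the number of variables is fixed.
\begin{enumerate}
\item[(BN)] A semialgebraic subset of the unit cube of dimension at most $f$ and complexity $\beta$ (the sum of the degrees in its description) is the union of the images of $(2\beta m)^{O(1)}$ maps $\phi$ from $(0,1)^f$ with $|\partial^\alpha\phi|\leq\alpha!$ for $|\alpha|\leq m$ \cite[Theorem 1]{BN}.
\item[(G)] If a polynomial does not vanish identically on a non-singular trajectory of a polynomial vector field, its order of vanishing is bounded polynomially in the two degrees \cite{Ga}.
\item[(KPS)] If $f_1,\dots,f_m$ are integer polynomials without a common complex zero, there are integer polynomials $g_i$ with $\sum g_if_i\in\IZ\setminus\{0\}$. Here $\deg g_i$ and $\log\|g_i\|$ are bounded polynomially in $m$, $\max\deg f_i$ and $\max\log\|f_i\|$ \cite[Theorem 1]{KPS}.
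\end{enumerate}

\begin{lemma}\label{lem:count}
Given $r+s\geq1$ and $k\geq1$, there is a constant $C$ with the following property. Let $2\leq L\leq R$. Let $\omega_1,\dots,\omega_{r+s}\in\cF$ satisfy $|\omega_i|\leq e^L$, and let $Q$ be a complex polynomial with $\deg Q\leq k$ and $\|Q\|=1$. Let $\Theta\subset\cF^r\times\IC^s$ be a set of points with $|\theta_i|\leq R$ and
\[
\theta_i=\frac{a_i\omega_i+b_i}{c_i\omega_i+d_i},\qquad a_i,b_i,c_i,d_i\in\IZ\cap[-e^L,e^L].
\]
With $\cL$ and $N_0$ as in Lemma \ref{lem:ax}, assume for all $\theta\in\Theta$ that
\begin{enumerate}
\item[(a)] $|Q(\pi(\theta))|\leq\exp(-L^CR)$;
\item[(b)] $|\Phi_N(j(\theta_i),j(\theta_{i'}))|\geq e^{-R}$ for $i<i'\leq r$ and $N\leq N_0$;
\item[(c)] $|\lambda(\theta)-\lambda(\theta')|\geq e^{-R}$ for $\lambda\in\cL$ and $\theta'\in\Theta\setminus\{\theta\}$.
\end{enumerate}
Then $\#\Theta\leq R^C$.
\end{lemma}

\begin{proof}
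Otherwise, there is a sequence of counterexamples with $C\to\infty$. Put $g=4(r+s)$, and choose for each $\theta$ a vector $\gamma=(a_i,b_i,c_i,d_i)_i\in\IZ^g$. These vectors form a large set $\Gamma$. In particular $L\to\infty$. We regard $\theta$ as a rational function of $\gamma$.

\textit{Step 1: an algebraic manifold containing $\Gamma$.} Call $S\subseteq\{1,\dots,g\}$ \emph{dependent} if a non-zero polynomial of degree $L^{O(1)}$ in the coordinates $\gamma_S$ vanishes on $\Gamma$. By Cramer's rule, it can be chosen with integer coefficients of size $\exp(L^{O(1)})$. We shrink $\Gamma$ until further shrinking creates no new dependent set. Let $S$ be a maximal independent set. It is non-empty because $\Gamma$ is large.

For each $i\notin S$, there is a relation $G_i(\gamma_S,\gamma_i)=0$ on $\Gamma$. Its leading coefficient in $\gamma_i$ cannot vanish on a large subset. After shrinking, $\gamma_i$ is therefore a root of the same finite multiplicity at all points. Replacing $G_i$ by a derivative, we may assume that $\Pi=\prod_{i\notin S}\partial G_i/\partial\gamma_i$ vanishes nowhere on $\Gamma$. Thus $|\Pi|\geq1$ there.

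Put $H=\lceil e^L\rceil+1$. Let $W$ be the set of points of $(-H,H)^g$ where the $G_i$ vanish and neither $\Pi$ nor a denominator of $\theta$ does. It is a manifold with local coordinates $\gamma_S$. For $u\in\IZ^S$, let $\xi_u$ be the polynomial vector field with $\xi_u\gamma_i=u_i\Pi$ for $i\in S$ and $\xi_uG_i=0$ for $i\notin S$.

Let $\lambda\in\cL$. Consider the subset of $W$ where all partial derivatives of $\lambda(\theta)$ in the coordinates $\gamma_S$ are at most $e^{-3R}$ in absolute value. By (BN), it is covered by $L^{O(1)}$ charts, on each of which $\lambda(\theta)$ varies by $O(He^{-3R})$. By (c), it contains only $L^{O(1)}$ points of $\Gamma$, and we remove these for every $\lambda$. At each remaining point, the polynomial $u\mapsto\prod_\lambda\xi_u\lambda(\theta)$ has norm at least $e^{-O(R)}$. After shrinking, there is thus one $u\in\{0,\dots,\#\cL\}^S$ such that $\xi=\xi_u$ satisfies
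\begin{equation}\label{eq:xi}
\prod_{\lambda\in\cL}|\xi\lambda(\theta)|\geq e^{-O(R)}\quad\text{on }\Gamma.
\end{equation}

\textit{Step 2: a derivative that is not too small.} We enlarge the list of variables $\gamma$. We adjoin the $\omega_i$, the coefficients of $Q$, and a variable $\varpi$ standing for $2\pi\sqrt{-1}$, all with derivative zero. We adjoin $v_i$, standing for $(c_i\omega_i+d_i)^{-1}$, so that $\theta_i$ becomes a polynomial. Finally, we adjoin a point $(e_{2,i},e_{4,i},e_{6,i})$ for each $i\leq r$, moving by $\varpi(\xi\theta_i)\mathcal R$, and a variable $q_i$ for each $i>r$, with $\xi q_i=\varpi(\xi\theta_i)q_i$. Then $\xi$ is a polynomial vector field over $\IQ$ in a bounded number of variables, of degree and logarithmic height $L^{O(1)}$.

Let $\Omega=\prod_i(e_{4,i}^3-e_{6,i}^2)$ and $F=\Omega^kQ(J_1,\dots,J_r,q)$. Let $Q_\alpha$ be the variable that stands for a largest coefficient of $Q$, and set
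\[
\Psi=\varpi\,Q_\alpha\,\Pi\,\Omega^{\kappa}\prod_{i>r}q_i\prod_{\lambda\in\cL}\xi\lambda(\theta)\prod_{i<i',\ N\leq N_0}\Phi_N(J_i,J_{i'}).
\]
Here $\kappa$ is a constant such that $\Psi$ is a polynomial divisible by $\Omega$.

For a suitable $M=L^{O(1)}$, we claim that $\Psi$ vanishes at every common complex zero of $F,\xi F,\dots,\xi^MF$ and the $v_i(c_i\omega_i+d_i)-1$. Suppose $\Psi\neq0$ at such a point. The trajectory through it is non-singular, so $F$ vanishes on it by (G). Along the trajectory, $\gamma_S$ moves on a line and the $G_i$ are constant. So the $\theta_i$ are algebraic functions of one variable. With $\theta_i'=\varpi\theta_i/(2\pi\sqrt{-1})$, Section \ref{sub:ax} gives $J_i=j(g_i\theta_i')$ for some $g_i\in\SL_2(\IC)$, and $q_i=\ee(\theta_i'+\mathrm{const})$. Lemma \ref{lem:ax} then shows that a factor of $\Psi$ vanishes, a contradiction.

Apply (KPS) to these polynomials, cleared of denominators, and to $1-T\Psi$ with a new variable $T$. For $\gamma\in\Gamma$, substitute the actual values of all variables and $T=1/\Psi$. All these values are at most $e^{O(R)}$ in absolute value, by (b) and (\ref{eq:xi}). We obtain
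\begin{equation}\label{eq:jet}
\max_{i\leq M}|\xi^iF|\geq\exp(-L^{O(1)}R)\quad\text{on }\Gamma.
\end{equation}

\textit{Step 3: $\Gamma$ is close to a set of smaller dimension.} Put $D=\lceil L\rceil^{2g}$ and $m=D\lceil L\rceil^2$. There is $t_0=\exp(-L^{O(1)})$ such that the trajectory $\gamma(t)$ through any $\gamma\in\Gamma$ is holomorphic for $|t|\leq t_0$, stays within $4^{-m}$ of $\gamma$, and moves $\theta$ by at most $1/100$. On this disc $|F|\leq e^{O(R)}$. For real $t$, the trajectory lies in $W$.

By (\ref{eq:jet}) and Cauchy's estimate, $|F|$ reaches $\exp(-L^{O(1)}R)$ on $|t|\leq t_0/2$. By the two-constants theorem, a bound of the same form holds on $[-t_0,t_0]$. As $\Omega$ is bounded, $|Q(\pi(\theta))|$ exceeds $4\epsilon$ somewhere on this real arc, for some $\epsilon=\exp(-L^{O(1)}R)$ independent of $\gamma$. At $t=0$ it is eventually at most $\epsilon$, by (a) and because $C\to\infty$.

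Shrink $\Gamma$ so that all $\theta$ lie in one polydisc of radius $1/100$. On the concentric polydisc of radius $1/50$, approximate $Q\circ\pi$ within $\epsilon/2$ by a Taylor polynomial $Q^*$ of degree $L^{O(1)}R$. Choose $\epsilon'\in[2\epsilon,3\epsilon]$ such that $W'=W\cap\{|Q^*(\theta)|=\epsilon'\}$ has dimension less than $f=\#S$. This semialgebraic set has complexity $R^{O(1)}$. By the intermediate value theorem, each point of $\Gamma$ lies within $4^{-m}$ of it.

\textit{Step 4: interpolation.} Rescale $[-H,H]^g$ to the unit cube, so that the points of $\Gamma$ have denominator $2H$. Cover $W'$ by $R^{O(1)}$ charts of order $m$ as in (BN), and cut their domains into cubes of side $1/8$. After shrinking, $\Gamma$ lies within $4^{-m}$ of the image of one cube under one chart $\phi$.

For a monomial of degree at most $D$ in the components of $\phi$, the Taylor coefficients of order at most $m$ are bounded by $2^{m+gD}=2^{m+o(m)}$. There are at least $D^f/f!\geq8m^{f-1}$ such monomials in the coordinates $\gamma_S$, and at most $m^{f-1}$ Taylor coefficients of order less than $m$. The box principle gives a non-zero $G\in\IZ[\gamma_S]$ of degree at most $D$, with coefficients bounded by $2^{m/2}$, such that these Taylor coefficients of $G\circ\phi$ at the centre of the cube are at most $2^{-m}$ in absolute value.

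By Taylor's formula, $|G|\leq2^{-m+o(m)}$ on the image of the cube, and hence on $\Gamma$. But a non-zero value of $G$ on $\Gamma$ has absolute value at least $(2H)^{-D}=2^{-o(m)}$. So $G$ vanishes on $\Gamma$, contrary to the independence of $S$.
\end{proof}

\subsection{Very small values}

For the rest of this section, $P$ is a fixed non-zero polynomial, $k\geq1$ bounds its degree, and $x$ runs through a strict sequence. Largeness now refers to the parameter $\ell$. Lemma \ref{lem:count} does not apply directly, because $y(x^\sigma)$ can be of size $|\Delta|^{1/2}$.

\begin{lemma}\label{lem:verysmall}
There is a constant $c$ such that eventually all but at most $\ell^c$ conjugates $z$ of $x$ satisfy
\[
|P(z)|\geq\|P(z_I,\cdot)\|\exp(-c\,y(z)-\ell^c)\quad\text{for some }I\subsetneq\{1,\dots,n\}.
\]
\end{lemma}

\begin{proof}
Otherwise there is a large set $\Sigma$ of conjugates that violate the inequality for every $I$, with $c\to\infty$. For $z\in\Sigma$, write $\tau_i=\tau(z_i)$ and $q_i=\ee(\tau_i)$.

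\textit{Step 1.} Let $\Lambda$ be the group of fixed vectors $\alpha\in\IZ^n$ such that $\alpha\cdot\tau$ is eventually constant on $\Sigma$. It is saturated, so we may assume that no shrinking enlarges it. For fixed $\alpha\notin\Lambda$, the fibres of $\alpha\cdot\tau$ on $\Sigma$ then have $\ell^{O(1)}$ elements.

Let $I$ index the constant coordinates. It is a proper subset, as $\Sigma$ is large. After shrinking, the other indices fall into two sets $A$ and $S$, with $\im\tau_i\leq\ell^{O(1)}$ for $i\in A$ and $\im\tau_i\geq\ell^\infty$ for $i\in S$. The polynomial $P(z_I,\cdot)$ is non-zero and independent of $z\in\Sigma$. Let $w$ be the coefficient vector of $P_w=P(z_I,\cdot)/\|P(z_I,\cdot)\|$. We may assume that $w\to w_0\neq0$.

Write $q=(q_i)_{i\in S}$. Treating $w$ and $q$ as variables, expand
\[
P_w(X_A,\tilde\jmath(q))\prod_{i\in S}q_i^k=\sum_\beta F_\beta(w,q)X_A^\beta.
\]
Choose a complement $\Lambda'$ to $\Lambda_S=\Lambda\cap\IZ^S$ in $\IZ^S$. For $a\in\Lambda'$, let $F_{\beta,a}$ be the part of the series $F_\beta$ whose $q$-exponents lie in $a+\Lambda_S$. On $\Sigma$ we have $F_{\beta,a}=c_{\beta,a}q^a$, with $c_{\beta,a}$ independent of $z$.

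\textit{Step 2.} Work in the Noetherian local ring of holomorphic germs at $(w_0,0)$. Let $\mathfrak a$ be the ideal generated by all $F_{\beta,a}$, and $\mathfrak q$ the ideal generated by the $q_i$. By Krull's theorem, $F_\beta\in\mathfrak a$. By the Artin--Rees lemma, $\mathfrak a\cap\mathfrak q^m\subseteq\mathfrak q\mathfrak a$ for some $m$. Hence there is a finite set $\mathcal A\subset\Lambda'$ such that the $F_{\beta,a}$ with $a\in\mathcal A$ generate $\mathfrak a$ and
\begin{equation}\label{eq:tail}
F_\beta-\sum_{a\in\mathcal A}F_{\beta,a}\in\mathfrak q\mathfrak a.
\end{equation}
Let $M$ be the maximum of the $|F_{\beta,a}|$ with $a\in\mathcal A$. We claim that $\log M\geq-O(y(z)+\ell)$ on $\Sigma$.

Choose $u\in\IR^S$ orthogonal to $\Lambda_S$ with all $u_i\neq0$. This is possible because $\Lambda_S$ is saturated and contains no standard basis vector. Let $(w,q)$ be a zero of $\mathfrak a$ near $(w_0,0)$ with all $q_i\neq0$. The flow $q_i\mapsto q_i\ee(tu_i)$ multiplies each generator by a scalar, so all $F_\beta$ vanish along it for small $t$. As $w\neq0$, Lemma \ref{lem:ax} gives $\Phi_N(\tilde\jmath(q_i),\tilde\jmath(q_{i'}))=0$ for some $i\neq i'$ and some bounded $N$.

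Form the product of these finitely many functions $\Phi_N$ and a large power of $\prod q_i$. By the analytic Nullstellensatz, a power of this product lies in $\mathfrak a$. On $\Sigma$, each $\Phi_N$ is non-zero by strictness, and has absolute value at least $e^{-O(\ell)}$ by (\ref{eq:sep}). This proves the claim.

On $\Sigma$ we have $|q_i|\leq\exp(-\ell^\infty)$ for $i\in S$ and $|z_i|\leq\exp(\ell^{O(1)})$ for $i\in A$. The claim, the definition of $\Sigma$ and (\ref{eq:tail}) therefore give
\begin{equation}\label{eq:finite}
\Bigl|\sum_\beta\sum_{a\in\mathcal A}c_{\beta,a}q^az_A^\beta\Bigr|\leq M\exp(-\ell^\infty).
\end{equation}

\textit{Step 3.} After shrinking, one pair $(\beta_0,a_0)$ attains the maximum $M$ throughout $\Sigma$. We may also assume that each ratio $|c_{\beta,a}q^a|/M$ is everywhere at least $\exp(-\ell^{O(1)})$ or everywhere at most $\exp(-\ell^\infty)$. We drop the terms of the second kind from (\ref{eq:finite}). For the others, $(a-a_0)\cdot\tau$ varies by at most $\ell^{O(1)}$ on $\Sigma$.

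Let $b_1,\dots,b_s$ be a basis of the group generated by these $a-a_0$. Fix a point of $\Sigma$ with periods $\tau^*$, and put
\[
\theta=\bigl((\tau_i)_{i\in A},\ b_1\cdot(\tau-\tau^*),\dots,b_s\cdot(\tau-\tau^*)\bigr).
\]
Then $|\theta_i|\leq\ell^{O(1)}$. Divide (\ref{eq:finite}) by $c_{\beta_0,a_0}q^{a_0}$, clear negative exponents and normalize. We get a polynomial $Q$ of bounded degree with $\|Q\|=1$ and $|Q(\pi(\theta))|\leq\exp(-\ell^\infty)$ on $\Sigma$. In particular, $Q$ has at least one variable.

We apply Lemma \ref{lem:count} with all $\omega_i=\omega$ and with $L=R$ a large fixed power of $\ell$. By (\ref{eq:ni}), the $\theta_i$ have the required form, with integers of size $e^{O(\ell)}$. We have just proved (a), and (b) follows from strictness and (\ref{eq:sep}). Up to a constant, each $\lambda(\theta)$ with $\lambda\in\cL$ equals $\alpha\cdot\tau$ for some $\alpha\notin\Lambda$, so its fibres have size $\ell^{O(1)}$. A greedy choice gives a large subset of $\Sigma$ on which every $\lambda(\theta)$ is injective. Distinct values differ by at least $e^{-O(\ell)}$, which gives (c). So this large subset has at most $R^C$ elements, a contradiction.
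\end{proof}

\subsection{Moderately small values}

The loss $\ell^c$ in Lemma \ref{lem:verysmall} exceeds the main term of Theorem \ref{thm:norm}. To reduce it, we count among the neighbours $x^{\sigma\sigma_p}$ of one conjugate. We first show that such neighbours are usually separated, by a resultant argument in the spirit of Linnik's basic lemma.

\begin{lemma}\label{lem:pairs}
Let $z\neq z'$ be singular moduli with CM-field $K$ and discriminants of size $e^{O(\ell)}$, and assume $|\Delta(z)|\geq\ell^\infty$. Put $\epsilon=\exp(-\ell^{1/4})$. Then $\Pr(\dist(z^\sigma,z'^\sigma)\leq\epsilon)\leq\ell^{-\infty}$.
\end{lemma}

\begin{proof}
Suppose the probability is at least $\ell^{-c}$ along a subsequence. By (\ref{eq:primes}), choose $\lceil\ell^{c+2}\rceil$ primes of size $\ell^{O(1)}$ that are good for $(z,z')$, and then a large constant $c'$. Discard those $\sigma$ for which $y(z^\sigma)>\ell^{c+1}$. Discard also those for which $\tau(z^\sigma)$ is within $\exp(-\ell^{1/5})$ of a root of a non-zero integer polynomial of degree at most $2$ and norm at most $\ell^{c'}$. By (\ref{eq:duke}), the remaining part $\mathcal S$ of our event has measure at least $\ell^{-c}/2$.

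By averaging, there is $\sigma$ with $\sigma\sigma_p\in\mathcal S$ for at least $\ell^2/2$ of our primes. Fix one of them, $p_0$. Let $\tau\in\cF$ and $\tau'\in\mathcal H$ be periods of $z^{\sigma\sigma_{p_0}}$ and $z'^{\sigma\sigma_{p_0}}$ at hyperbolic distance at most $\epsilon$.

Let $p$ be another of these primes. Multiplying $\IZ\tau+\IZ$ and $\IZ\tau'+\IZ$ by $\mathfrak p_0\overline{\mathfrak p}$ gives sublattices with invariants $z^{\sigma\sigma_p}$ and $z'^{\sigma\sigma_p}$. Their bases are given by integer matrices $\gamma,\gamma'$ of determinant $p_0p$, which we can choose so that $\gamma\tau$ and $\gamma'\tau'$ are at distance at most $\epsilon$. Then $\gamma^{-1}\gamma'$ moves $\tau$ by at most $2\epsilon$, and its entries are $O(\im\tau)$. Its fixed point polynomial, multiplied by $p_0p$, has integer coefficients of size $\ell^{O(1)}$ and is at most $\epsilon\ell^{O(1)}$ in absolute value at $\tau$. By the choice of $\mathcal S$, this polynomial is zero. Hence $\gamma'=\pm\gamma$.

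The primitive quadratic forms attached to $\tau$ and $\tau'$ thus both vanish modulo $p$ on the rows of $\gamma$. One of these rows is non-zero modulo $p$, so $p$ divides the resultant of the two forms. This resultant is non-zero, since $z\neq z'$, and has size $e^{O(\ell)}$. It cannot have $\ell^2/2-1$ prime factors.
\end{proof}

\begin{lemma}\label{lem:moderate}
Let $c>0$. After passing to a subsequence, there is $I\subsetneq\{1,\dots,n\}$ such that
\[
\Pr\Bigl(y(x^\sigma)\leq\ell^c\ \text{ and }\ |P(x^\sigma)|<\|P(x_I^\sigma,\cdot)\|\exp\bigl(-\ell^{1/2}y(x^\sigma)\bigr)\Bigr)\leq\ell^{-\infty}.
\]
\end{lemma}

\begin{proof}
We may assume that $|\Delta(x_i)|\leq\ell^{O(1)}$ for $i\in I$ and $|\Delta(x_i)|\geq\ell^\infty$ for $i\notin I$. Since $|\Delta|\leq\prod|\Delta(x_i)|$, the set $I$ is proper.

Suppose the assertion fails. The tuple $x_I^\sigma$ takes only $\ell^{O(1)}$ values. Along a subsequence, our event therefore has a subset $\mathcal S$ of measure at least $\ell^{-c_1}$ on which $x_I^\sigma$ is constant and $y_0\leq y(x^\sigma)\leq2y_0$, for some $y_0\leq\ell^c$. Let $Q$ be the normalization of $P(x_I^\sigma,\cdot)$ for $\sigma\in\mathcal S$. Let $C$ be the constant of Lemma \ref{lem:count} for $r=n-\#I$ and $s=0$.

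Choose $\lceil\ell^{c_1+C(c+1)+1}\rceil$ good primes of size $\ell^{O(1)}$. For a set of $\sigma$ of measure at least $\ell^{-c_1}/2$, more than $\ell^{C(c+1)}$ of them satisfy $\sigma\sigma_p\in\mathcal S$. We apply Lemma \ref{lem:pairs} to two kinds of pairs, with $i,i'\notin I$:
\begin{itemize}
\item the pairs $(x_i^{\sigma_p},x_i^{\sigma_{p'}})$ with $p\neq p'$, whose entries differ by (\ref{eq:distinct});
\item the pairs $(x_i^{\sigma_p},z')$ with $\Phi_N(x_{i'}^{\sigma_p},z')=0$, $i'\neq i$ and $N\leq N_0$, whose entries differ by strictness.
\end{itemize}
There are $\ell^{O(1)}$ pairs. So we can choose $\sigma$ as above such that the $\sigma$-conjugates of the entries of each pair are more than $\exp(-\ell^{1/4})$ apart.

Let $\Theta$ consist of the points $(\tau(x_i^{\sigma\sigma_p}))_{i\notin I}$ with $\sigma\sigma_p\in\mathcal S$, and put $\omega_i=\tau(x_i^\sigma)$. Each $\theta_i$ is the image of $\omega_i$ under an integer matrix of determinant $p$. Both points lie in $\cF$ and have imaginary part $\ell^{O(1)}$, so the entries of this matrix are $\ell^{O(1)}$. Take $L=O(\log\ell)$ and $R=\ell^{1/3}y_0$. Condition (a) holds because $L^CR\leq\ell^{1/2}y_0$. Conditions (b) and (c) hold by the choice of $\sigma$ and (\ref{eq:dist}). Hence $\#\Theta\leq R^C\leq\ell^{C(c+1)}$, a contradiction.
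\end{proof}

\section{Proof of Theorems \ref{thm:units} and \ref{thm:norm}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
By the Andr\'e--Oort theorem \cite{Pi}, a non-zero polynomial vanishes at only finitely many terms of a strict sequence. Put $k_i=\deg_{X_i}P$. The bound $\cN(P(x))\leq\sum k_ih(x_i)+O(1)$ is trivial, and it also holds for each Galois conjugate of $P$. Since $\cN$ is additive, it suffices to treat the product of these conjugates. So we may assume $P\in\IZ[X_1,\dots,X_n]$. Define
\[
\lambda_P(\sigma)=\log\frac{\|P\|\prod_i\br{x_i^\sigma}^{k_i}}{|P(x^\sigma)|}\geq0.
\]
Then $\cN(P(x))=\sum k_ih(x_i)-\IE\lambda_P+O(1)$. By (\ref{eq:height}), it remains to prove $\IE\lambda_P=o(\ell)$. We use induction on $n$, the case $n=0$ being trivial, and we may pass to subsequences.

Let $E=1+\sum\lambda_{P'}$, where $P'$ runs over the non-zero coefficients of $P$ with respect to all non-empty sets of variables. By induction, $\IE E=o(\ell)$. For every proper subset $I$, we have $\log\|P(x_I^\sigma,\cdot)\|\geq-E$.

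Write $y=y(x^\sigma)$. Let $c$ be the constant of Lemma \ref{lem:verysmall}, and let $\mathcal S_1\subseteq G$ correspond to its exceptional conjugates. Let $\mathcal S_2$ be the event of Lemma \ref{lem:moderate}. We use Theorem \ref{thm:lower} with $\varepsilon=1/2$ on $\mathcal S_1$. Outside $\mathcal S_1$, we use Lemma \ref{lem:verysmall} if $y>\ell^c$ or $\sigma\in\mathcal S_2$, and the definition of $\mathcal S_2$ otherwise. This gives $\lambda_P\ll y+E'$ on all of $G$, where
\[
E'=E+\ell^{1/2}\min\{y,\ell^c\}+\ell^c\,\mathbf 1_{\mathcal S_2}+|\Delta|^{1/2}e^{-\sqrt\ell}\,\mathbf 1_{\mathcal S_1}.
\]
The second term has mean $O(\ell^{1/2}\log\ell)$ by (\ref{eq:trunc}). The third has mean $o(1)$. So has the fourth, because $\Pr(\mathcal S_1)\leq\ell^c/d\ll\ell^{c+2}|\Delta|^{-1/2}$ by (\ref{eq:class}). Thus $\IE E'=o(\ell)$, and clearly $\lambda_P\ll\min\{\lambda_P,y\}+E'$.

Let $i$ be an index with $y(x_i^\sigma)=y$. Let $y'$ be the largest of the other $y(x_{i'}^\sigma)$, with $y'=0$ if $n=1$. The leading coefficient of $P$ in $X_i$ has absolute value at least $e^{-E}$ at $x^\sigma$, and the other coefficients are at most $e^{O(1+y')}$. If $y$ exceeds a large multiple of $E+y'$, the leading term dominates, and then $\lambda_P\ll E+y'$. In all cases, therefore, $\min\{\lambda_P,y\}\ll E+y'$. Lemma \ref{lem:cusp} gives $\IE y'=o(\ell)$, and so $\IE\lambda_P=o(\ell)$.
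\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:units}]
Let $Z$ be an irreducible component of the Zariski closure of the points in question. It is special by \cite{Pi}. We have to show that $P$ has no zero on $Z$. This is clear if $Z$ is a point.

Otherwise, there is a finite surjective morphism $Y(M)^r\to Z$ over $\IQbar$ such that the invariants $j_1,\dots,j_r$ of the factors are among the coordinates on $Z$. Let $u$ be the pull-back of $P$, and suppose that $u$ has a zero. Choose a generic sequence of points $z\in Y(M)^r$ above our special points. Then $u(z)$ is a unit, and the sequence $(j_1(z),\dots,j_r(z))$ is strict.

Apply the Manin--Drinfeld theorem \cite{KL} in each factor. We get an integer $e\geq1$, integers $k_i$ and a product $v$ of modular units in the separate variables, such that $u'=u^ev$ has the same order as $\prod j_i^{k_i}$ along each boundary divisor of $X(M)^r$. Suitable integer multiples of $v$ and $v^{-1}$ are integral over $\IZ[j_1,\dots,j_r]$. Hence $\cN(u'(z))=O(1)$.

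Let $P'$ be the product of the $m$ translates of $u'$ under the Galois group of $Y(M)^r\to Y(1)^r$. It is a non-zero polynomial in $j_1,\dots,j_r$ of partial degrees $mk_i$. So all $k_i\geq0$, and not all of them vanish because $P'$ has a zero. Every translate of $u'$ is $O(\prod\br{j_i}^{k_i})$, and so are its conjugates over $\IQ$. Using this bound for the $m-1$ factors other than $u'$, we get
\[
\cN\bigl(P'(j_1(z),\dots,j_r(z))\bigr)\leq(m-1)\sum_ik_ih(j_i(z))+O(1).
\]
Now apply Theorem \ref{thm:norm} to the coordinates with $k_i>0$. With (\ref{eq:height}), it shows that the left-hand side is $(m+o(1))\sum k_ih(j_i(z))$. This is a contradiction, since the heights tend to infinity.
\end{proof}

\end{document}
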